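\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\newcommand{\IC}{\mathbb C}
\newcommand{\IR}{\mathbb R}
\newcommand{\IA}{\mathbb A}
\newcommand{\g}{\mathfrak g}
\newcommand{\lh}{\mathfrak h}
\newcommand{\lk}{\mathfrak k}
\newcommand{\lp}{\mathfrak p}
\newcommand{\lz}{\mathfrak z}
\newcommand{\lm}{\mathfrak m}
\newcommand{\gM}{\mathfrak M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\hG}{\widehat G}
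\newcommand{\hK}{\widehat K}
\newcommand{\Si}{\Sigma}
\newcommand{\eps}{\epsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\db}{\bar\partial}
\newcommand{\MB}{\cM_{\rm B}}
\newcommand{\MDR}{\cM_{\rm DR}}
\newcommand{\MDol}{\cM_{\rm Dol}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title{Good parahoric connections and nonabelian Hodge spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The moduli spaces of good meromorphic connections on parahoric torsors will be shown to be nonabelian Hodge spaces, as conjectured by Boalch. For any reductive group (possibly twisted), any irregular classes (possibly ramified), and any weights and residue orbits, the Dolbeault, De Rham and Betti spaces are three algebraic structures on one hyperk\"ahler orbifold. The Dolbeault space is always an algebraic integrable system. The metric is complete when the residues are semisimple and there are no reducible solutions.
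\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Wild character varieties have been constructed for every complex reductive group and every kind of pole \cite{gbs,twcv}. Boalch and Yamakawa \cite{BY} identified their points as the semisimple Stokes local systems, and their stable points as the irreducible ones. These varieties are expected to be one face of a richer object. Following \cite{hit70} Defn.~7, a \emph{nonabelian Hodge space} is a hyperk\"ahler manifold or orbifold with three preferred algebraic structures (Dolbeault, De Rham, Betti), the first of which is a symplectic leaf of a meromorphic Hitchin system and is an algebraic integrable system. The prototype is due to Hitchin \cite{Hit,Hit2}. In the irregular case the basic statement is the following.

\begin{thm}[\cite{Sab,BB}]\label{thm:BB}
Let $G=\GL_n(\IC)$ and fix unramified irregular types, parabolic weights and residue orbits. The moduli space of stable connections is hyperk\"ahler, and in another complex structure it is a moduli space of meromorphic Higgs bundles. The metric is complete if the residues are semisimple and there are no strictly semistable points.
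\end{thm}

For other groups one needs parahoric torsors in place of parabolic bundles \cite{logahoric}. A connection or Higgs field on such a torsor is called \emph{good} if, on a cyclic cover of a disc around each pole, it is the sum of a diagonal irregular part and a logarithmic parahoric part. Boalch conjectured that nonabelian Hodge theory and the Riemann--Hilbert correspondence extend to the good objects (\cite{hit70} Rmk.~6). In the form given in \cite{BY} \S1.3, the conjecture covers all irreducible Stokes local systems, with both formal and interior twists, and predicts complete hyperk\"ahler orbifolds having the full structure of a nonabelian Hodge space. The aim of this article is to prove it.

\subsection{Summary of main results}

Let $\Si$ be a compact Riemann surface, $\alpha\subset\Si$ a finite non-empty subset, and $\Si^\circ=\Si\setminus\alpha$. Let $G$ be a connected complex reductive group, twisted over $\Si^\circ$ in any Out-finite way. Fix a \emph{type} $\tau$ (Defn.~\ref{def:type}). This amounts to an irregular class, a real parahoric weight and a residue orbit at each point of $\alpha$, with no restriction on any of them. It determines four moduli spaces:
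\begin{align*}
\gM(\tau)&: \text{ irreducible harmonic torsors (\S\ref{sn:hk}),}\\
\MDol(\tau),\ \MDR(\tau)&: \text{ stable good Higgs torsors, stable good connections (\S\ref{sn:good}),}\\
\MB(\tau)&: \text{ stable filtered Stokes local systems (\S\ref{sn:betti}).}
\end{align*}
The parameters of the last three are related by Simpson's rule \cite{S90}, written out in \eqref{eq:table} and \eqref{eq:sigma}. By an algebraic orbifold we mean a smooth Deligne--Mumford stack of finite type.

\begin{thm}\label{thm:main}
For every type $\tau$, the $L^2$ metric makes $\gM(\tau)$ a hyperk\"ahler orbifold, with complex structures $I_0,I_1,I_2$. The other three spaces are algebraic orbifolds, and there are isomorphisms of complex analytic orbifolds
$$(\gM(\tau),I_0)\cong\MDol(\tau),\qquad (\gM(\tau),I_1)\cong\MDR(\tau)\cong\MB(\tau).$$
\end{thm}

Let $\chi:\MDol(\tau)\to\IA$ be the Hitchin map. We take it to record the differentials $\tr\Phi^j$, $1\le j\le\dim V$, in a faithful representation $V$, so that $\IA$ is a finite dimensional vector space.

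\begin{thm}\label{thm:int}
For every type $\tau$, each connected component $\cM$ of $\MDol(\tau)$ is an algebraic integrable system: the components of $\chi$ Poisson commute, $\dim\chi(\cM)=\frac12\dim\cM$, and the connected components of the generic fibres are Lagrangian abelian varieties.
\end{thm}

Composing with a generic linear projection gives a map to an affine space of half the dimension, as in \cite{hit70} Defn.~1. Note that $\chi$ is not proper in general, so the compactness of the generic fibres is a genuine assertion.

\begin{thm}\label{thm:complete}
Suppose the residues of $\tau$ are semisimple and every harmonic torsor of type $\tau$ is irreducible. Then $\chi$ is proper and $\gM(\tau)$ is complete. The second hypothesis holds whenever $\tau$ is generic in the sense of \S\ref{ss:generic}.
\end{thm}

Taking the Betti weights to be zero gives the spaces studied in \cite{twcv,BY}.

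\begin{cor}\label{cor:wcv}
Fix a wild Riemann surface with any Out-finite group, and twisted conjugacy classes $\cC$ for the formal monodromies. Let $\MB^{\rm irr}(\cC)$ be the corresponding space of irreducible Stokes local systems.

$\bullet 1)$ $\MB^{\rm irr}(\cC)$ is a nonabelian Hodge space, and in particular is hyperk\"ahler.

$\bullet 2)$ It is complete if the classes $\cC$ are semisimple and no reducible Stokes local system has formal monodromies in $\cC$.

$\bullet 3)$ Every irreducible Stokes local system, equipped with suitable weighted filtrations, is a point of a complete nonabelian Hodge space.
\end{cor}

\subsection{Earlier work}

For vector bundles the correspondence between objects is known in full generality, by work of Simpson \cite{S90}, Sabbah \cite{Sab}, Biquard--Boalch \cite{BB} and Mochizuki \cite{Mo11,Mo21}. We use it as an input (Thm.~\ref{thm:Mo}). The proof of Thm.~\ref{thm:BB} in \cite{BB} is written for semisimple residues, the nilpotent case being indicated in a remark. For $\GL_n$ it is noted in \cite{hit70} that the same analysis allows ramification, and particular ramified spaces appear in \cite{FN,ES}. For constant $G$ the tame correspondence is in \cite{BGM,HKSZ}. The closest work to Thm.~\ref{thm:main} is by Huang--Sun \cite{HS1,HS2}, who treat constant $G$ with unramified irregular types and sketch the hyperk\"ahler quotient in that case.

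Integrability is known in the Poisson sense for $\GL_n$ \cite{Bot,Mar}, and for cotangent bundles of parahoric moduli stacks in genus at least two \cite{BKV}. Tame leaves with non-semisimple residues are studied for classical groups in \cite{LL,WWW}. Thm.~\ref{thm:int} has no condition on the group, the genus or the orbits, and its proof does not describe any spectral curve. Instead we show that the symplectic form extends holomorphically to any smooth model which is proper over $\IA$. This forces the generic fibres to be isotropic and of finite volume.

On the analytic side, the quotient construction follows \cite{Hit,BB}, the logarithmic weights are in the spirit of Biquard \cite{Biq}, and the Tannakian reduction is modelled on \cite{S92}. We treat the Higgs field as two extra covariant derivatives, so that a single scale of Sobolev spaces handles ramification, twists and nilpotent residues together.

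\subsection{Layout of the article}

Section \ref{sn:good} defines the good objects and the model solutions. Section \ref{sn:hk} constructs $\gM(\tau)$, and Section \ref{sn:HK} identifies it with the Dolbeault and De Rham spaces. Theorems \ref{thm:int} and \ref{thm:complete} are proved in Sections \ref{sn:int} and \ref{sn:complete}. Section \ref{sn:betti} treats the Betti space, which finishes Thm.~\ref{thm:main} and gives Cor.~\ref{cor:wcv}.

\subsection{Some other directions}

A footnote in \cite{hit70} asks whether the good leaves are exactly the integrable ones. Thm.~\ref{thm:int} gives one implication, and we do not address the other. Nor do we study the quasi-projectivity of the coarse moduli spaces or the connectedness of the Hitchin fibres.

\section{Good parahoric torsors}\label{sn:good}

\subsection{Twisted groups}

Let $V$ be a Hermitian vector space and $\hG\subset\GL(V)$ a linearly reductive group, stable under $g\mapsto g^*$, with identity component $G$. Let $\hK$ and $K$ be the unitary elements of $\hG$ and $G$. Put $F=\hG/G$ and fix a connected principal $F$-bundle $\cF\to\Si^\circ$. A \emph{torsor} will mean a principal $\hG$-bundle $E$ with an isomorphism $E/G\cong\cF$, so gauge transformations take values in $G$. A \emph{metric} on $E$ is a reduction to $\hK$.

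This includes the interior twists of \cite{twcv,BY}. Indeed, after an inner twist, which does not change the category of torsors, an Out-finite local system of groups has monodromy in a finite group $F\subset\Aut(G)$ (see the proof of \cite{BY} Thm.~7), and we take $\hG=G\rtimes F$.

Let $Z=Z(G)^F$ and $\lz=\Lie Z$. The group $Z$ acts on every object, and it will be removed from all the isotropy groups.

\subsection{Types}

Near $a\in\alpha$ choose a coordinate $z=e^{-w}$, with $w=s+i\vartheta$, and trivialise $\cF$ over the half-plane $s\gg0$. Let $\ka\in\hK$ lift the local monodromy of $\cF$. A \emph{$\ka$-frame} of $E$ is a compatible trivialisation over such a half-plane in which the deck transformation acts by $\ka$. A matrix function is \emph{$\ka$-periodic} if $f(w+2\pi i)=\ka f(w)\ka^{-1}$. Two $\ka$-frames differ by a $\ka$-periodic map to $G$.

A holomorphic $\ka$-periodic function of at most exponential growth has an expansion $\sum f_qe^{-qw}$, with $q$ in a discrete subset of $\IR$ determined by $\ka$. Its \emph{polar part} is the sum of the terms with $q\le0$. If the growth is subexponential then $f$ converges exponentially fast to $f_0$.

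\begin{defn}\label{def:type}
A \emph{type} $\tau$ consists of a triple $(\ka,\ph,N)$ at each $a\in\alpha$, where $\ka$ is as above, and:

$\bullet$ $\ph=\sum_k\ph_ke^{kw}$ is a $\ka$-periodic finite sum over rational $k\ge0$, whose coefficients are commuting normal elements of $\g$;

$\bullet$ $N$ is a nilpotent element of the centraliser $\g_a\subset\g$ of $\ka$ and all the $\ph_k$. It is normalised within its orbit so that $Y=[N,N^*]$ satisfies $[Y,N]=2N$.
\end{defn}

A \emph{parahoric torsor} is a holomorphic torsor on $\Si^\circ$ with a class of holomorphic $\ka$-frames at each puncture. Two frames are in the same class if they differ by a map with relatively compact image in $G$. These maps form the (extended) parahoric group, as in \cite{logahoric}. A metric is \emph{adapted} if its matrix in such a frame grows subexponentially in $s$, together with its inverse. An adapted metric determines the class of frames.

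Let $\la\in\{0,1\}$, so a $\la$-connection is a Higgs field or a connection. It is \emph{good of type $\tau$} if at each puncture there is a frame in the class (a \emph{good frame}) in which it equals
\begin{equation}\label{eq:good}
\la d+(\ph+N+\psi)\,dw,\qquad \psi\to0\ \text{ as }s\to\infty.
\end{equation}
For $\la=0$ this fixes a coadjoint orbit of the parahoric group, which is the condition defining a symplectic leaf.

Throughout, $\nu$ denotes a small positive constant depending only on $\tau$. Let $H\subset G$ be the centraliser of $\ph-\ph_0$, and $\lh=\Lie H$.

\begin{lem}\label{lem:split}
Consider $\la d+(\ph+\theta)dw$ with $\theta$ bounded, and let $l>0$. There is a gauge transformation tending to $1$ which makes the $\lh^\perp$-component of $\theta$ of order $O(e^{-ls})$, without changing the limit of the $\lh$-component. It is a finite product of exponentials of finite sums $\sum_{q>0}u_qe^{-qw}$, with the $u_q$ polynomial in the coefficients of $\theta$.
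\end{lem}

\begin{proof}
On $\lh^\perp$ we have $(\ad\ph)^{-1}=O(e^{-\nu s})$. If the $\lh^\perp$-component $\theta_\perp$ is $O(e^{-qs})$ with $q\ge0$, let $u$ be a sufficiently long truncation of $(\ad\ph)^{-1}\theta_\perp$. Then $e^u$ changes $\theta$ to $\theta-\theta_\perp+O(e^{-(q+\nu)s})$. Now iterate.
\end{proof}

In particular there are good frames with $|\psi|+|[\ph,\psi]|=O(e^{-\nu s})$. We call them \emph{split}.

These are the good objects of \cite{hit70}. Indeed such an object can be block diagonalised $\ka$-equivariantly into the form in the lemma. The limit of the bounded term then lies in $\lh$, and its Jordan decomposition gives $\ph_0+N$. Finally $\ka$, the compact torus determined by the $\ph_k$, and an $\mathrm{SU}(2)$ for $N$ in their centraliser lie in one compact group, which can be conjugated into $\hK$.

\begin{lem}\label{lem:closed}
The orbit of $\ph$ in the space of polar parts, under conjugation by the parahoric group, is closed.
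\end{lem}

\begin{proof}
Suppose the polar parts of $g_n\ph g_n^{-1}$ converge. Let $k$ be the top exponent of $\ph$ and $G_1=C_G(\ph_k)$. The orbit of the normal matrix $\ph_k$ under the centraliser $G^\ka$ is closed, since $\ph_k$ has minimal norm in it. After conjugating by a convergent sequence we may therefore assume $g_n(\infty)\in G_1$. If $k=0$ we are done.

Otherwise apply the iteration of Lem.~\ref{lem:split} with leading term $\ph_ke^{kw}$. After a further convergent sequence of conjugations the polar parts lie in $\g_1$. Write $g_n=e^{v_n}g_n'$, with $g_n'$ in $G_1$ and $v_n$ a decaying function with values in $\g_1^\perp$. The $\g_1^\perp$-component of $g_n\ph g_n^{-1}$ has size comparable to $e^{ks}|v_n|$. So $e^{ks}v_n\to0$, and $e^{v_n}$ can be dropped. Now subtract $\ph_ke^{kw}$, which is central in $\g_1$, and use induction on the number of terms of $\ph$.
\end{proof}

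\subsection{Stability}

For any representation $W$ of $\hG$, the bundle $E(W)$ is filtered by the growth of sections in the frames, so it has a parabolic degree. Letting $l\to\infty$ in Lem.~\ref{lem:split} shows that it is a good filtered $\la$-flat bundle in the sense of \cite{Mo21}. Subbundles are always taken to be meromorphic at $\alpha$.

A good $\la$-connection is \emph{stable} if the line bundles associated with the characters of $\hG$ have degree zero, and $\deg\lp<0$ for every invariant subbundle $\lp\subset\ad E$ of proper parabolic subalgebras. Put $\xi=\ph_0+\ph_0^*$ and
\begin{equation}\label{eq:table}
\tau_0=\tau=(\ka,\ph,N),\qquad \tau_1=(\ka e^{-2\pi i\xi},\,2\ph,\,N).
\end{equation}
The map $\tau\mapsto\tau_1$ is a bijection on types. Define $\MDol(\tau)$ and $\MDR(\tau)$ to be the reduced moduli stacks of stable good $\la$-connections of type $\tau_\la$, for $\la=0$ and $1$ respectively.

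\subsection{The model solution}

In the presence of a metric, a connection is written $D=d_A+\Phi+\Phi^*$, with $A$ unitary and $\Phi$ of type $(1,0)$. Put $D^0=\db_A+\Phi$ and $D^1=D$. Either operator determines $D$, and Hitchin's equations say that both have square zero. In a unitary $\ka$-frame define
$$D_\tau=d+\Bigl(\ph+\frac{2N-Y}{4s}\Bigr)dw+\Bigl(\ph^*+\frac{2N^*+Y}{4s}\Bigr)d\bar w.$$

\begin{lem}\label{lem:model}
For $\la=0,1$ there is a map $\gamma$ to $G$, with relatively compact image and commuting with $\ph$, such that $m=\gamma s^{-Y/2}$ intertwines the periodicity conditions of $\tau_\la$ and $\tau$, and
$$D_\tau^\la=m\circ\bigl(\db+\la\partial+((1+\la)\ph+N)dw\bigr)\circ m^{-1}.$$
In particular $D_\tau$ solves Hitchin's equations.
\end{lem}

\begin{proof}
For $\la=0$ take $\gamma=2^{-Y/2}$. For $\la=1$ put
$$Q=\ph_0w+\sum_{k>0}\ph_ke^{kw}/k,\qquad Y'=N+N^*,\qquad N'=(N-N^*-Y)/2.$$
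Then $D_\tau=d+dQ+dQ^*+\frac{Y'}{2s}ds+\frac{iN'}{s}d\vartheta$. We have $[N',N'^*]=Y'$ and $[Y',N']=2N'$, so some $c$ in the corresponding $\mathrm{SU}(2)$ conjugates $(Y,N)$ to $(Y',N')$. Take $\gamma=e^{Q-Q^*}e^{N'}c$. The formula follows from $e^{N'}Y'e^{-N'}=Y'-2N'$, and the periodicity from $Q(w+2\pi i)=\ka Q(w)\ka^{-1}+2\pi i\ph_0$.
\end{proof}

\section{The hyperk\"ahler quotient}\label{sn:hk}

\subsection{Function spaces}

Give $\Si^\circ$ a conformal metric equal to $|dw|^2$ on the ends, and extend $s$ to a positive function. Fix a torsor with a metric and unitary $\ka$-frames, and extend $D_\tau$ smoothly over $\Si^\circ$. The ends will always be taken to start at a sufficiently large value of $s$.

As in \cite{Hit}, a connection $D$ is locally the same as a unitary connection on $\IR^4$ invariant under two translations. Its covariant derivative $\nabla^D$ on matrix functions has four components: the two components of $d_A$, and the commutators with the two components of $i(\Phi+\Phi^*)$. All four are derivations preserving the metric. Write $\nabla=\nabla^{D_\tau}$.

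On an end there is an orthogonal decomposition $\End V=\mathfrak l\oplus\bigoplus_{k\ge0}\lm_k$. Here $\mathfrak l$ is the commutant of $\ph$, and $\lm_k$ is the sum of the eigenspaces of $\ad\ph$ whose eigenvalue has top exponent $k$. The summands are preserved by $\ka$ and $\g_a$, and $|[\ph,f]|\asymp e^{ks}|f|$ on $\lm_k$.

For $\ka$-periodic $f$, let $\Pi f(s)$ be the projection of $f$ to the commutant of $\ka$ and $\ph$, averaged over $\vartheta$. Put $f^\perp=f-\Pi f$. Then $\Pi$ commutes with $\nabla$, and on each circle
\begin{equation}\label{eq:poinc}
|[\ph,f]|\le C|\nabla f|,\qquad \int|f^\perp|^2d\vartheta\le C\int|\nabla f^\perp|^2d\vartheta .
\end{equation}
This is clear on the $\lm_k$, and follows from Fourier series on $\mathfrak l$. The terms of $\nabla$ of order $1/s$ are absorbed.

Let $\eta=\frac12+\eps$, where $\eps>0$ is small enough in terms of $\tau$. Put $L^p_\delta=s^{-\delta}L^p$ and
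$$W^0=L^2_{\eta+1},\qquad W^1=\{b\in L^2_\eta:\nabla b\in W^0\},\qquad W^2=\{u\in L^2_{\rm loc}:\nabla u\in W^1\}.$$
Cutting off with functions of $s/T$ shows that smooth compactly supported sections are dense in $W^1$.

\begin{lem}\label{lem:sob}
1) If $b\in W^1$ then $\Pi b=O(s^{-1-\eps})$ and $b^\perp\in L^2_{\eta+1}\cap L^4_{\eta+1}$. Hence $\|\,|b||b'|\,\|_{W^0}\le C\|b\|_{W^1}\|b'\|_{W^1}$.

2) Any $u\in W^2$ is bounded, and tends at each puncture to a limit $u_a$ commuting with $\ka$ and $\ph$. The space $W^2$ is a Banach algebra, and $W^1$ is a module over it.
\end{lem}

\begin{proof}
The function $s^{2\eta+1}|\Pi b|^2$ has integrable derivative. By \eqref{eq:poinc} and Kato's inequality, $s^{\eta+1}|b^\perp|$ lies in the ordinary Sobolev space $W^{1,2}\subset L^4$. This gives 1). Applying 1) to $\nabla u$ shows that $\Pi u$ converges, and that $|u^\perp|\in W^{1,4}$ tends to zero. The rest is the Leibniz rule.
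\end{proof}

\subsection{Linear theory}

Let $\cA=D_\tau+W^1$ be the affine space of connections, with its $L^2$ metric and Hitchin's complex structures $I_0,I_1,I_2$. For $\la=0,1$, the structure $I_\la$ is multiplication by $i$ on the variations of $D^\la$. The unitary gauge transformations in $W^2$ form a Banach Lie group $\mathcal K$ acting on $\cA$. The three moment maps $\mu=(\mu_0,\mu_1,\mu_2)$ are Hitchin's equations, and they take values in $W^0$ by Lem.~\ref{lem:sob}.

Let $d_Du=\nabla^Du$ for $\lk$-valued $u$, and put
$$\Delta_D=d_D^*d_D,\qquad \cD_Db=(d_D^*b,\ d_D^*I_0b,\ d_D^*I_1b,\ d_D^*I_2b).$$
Up to sign, the last three components are the derivative of $\mu$. Where $D$ is a solution we have $\cD_Dd_D=(\Delta_D,0,0,0)$. Integration by parts between $W^2$ and $W^1$ is valid, as one sees by cutting off with functions of $s/T$. Write $\cD_\tau,\Delta_\tau$ for the operators of $D_\tau$.

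On an end, the Weitzenb\"ock formula on $\IR^4$ says that $\cD_\tau^*\cD_\tau-\nabla^*\nabla$ is built from the commutators of the components of $\nabla$. Up to $O(s^{-2})$ these are combinations of $\ad\ph'$ and $\ad\ph'^*$. They vanish on $\mathfrak l\oplus\lm_0$, and on the other $\lm_k$ they contribute at most $Ce^{-\nu s}|\nabla b|^2$. So for $b$ compactly supported in an end,
\begin{equation}\label{eq:W}
\|\nabla b\|_{L^2}\le2\|\cD_\tau b\|_{L^2}+C\|b/s\|_{L^2}.
\end{equation}

\begin{lem}\label{lem:fred}
For every $D\in\cA$, the operator $\cD_D:W^1\to(W^0)^4$ has finite dimensional kernel and closed range, and $\Delta_D:W^2\to W^0$ is Fredholm of index zero.
\end{lem}

\begin{proof}
Approximating $D-D_\tau$ by compactly supported forms shows that both operators are compact perturbations of those of $D_\tau$. So let $D=D_\tau$.

For the first claim it suffices to prove $\|b\|_{W^1}\le C\|\cD_\tau b\|_{W^0}$ for $b$ compactly supported in an end. For $b^\perp$, apply \eqref{eq:W} to $s^{\eta+1}b^\perp$ and absorb the errors using \eqref{eq:poinc}. On $\Pi b$ the operator is equivalent to $\partial_s+B/s$ for a constant matrix $B$. Hardy's inequality gives the estimate provided no eigenvalue of $B$ has real part $1+\eps$, and this holds for small $\eps$.

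For the second claim, let $\omega_0\ge0$ be a non-zero bump function. We show that $\Delta_\tau+\omega_0$ is invertible. It is injective by integration by parts. By the inequalities of Kato and Hardy, $\|u/s\|_{L^2}^2\le C\int(|\nabla u|^2+\omega_0|u|^2)$. So for $f\in W^0$ the Lax--Milgram theorem gives a solution of $(\Delta_\tau+\omega_0)u=f$ with $\nabla u\in L^2$. To see that $u\in W^2$ we may cut it off to an end, and treat $u^\perp$ and $\Pi u$ separately.

For $v=u^\perp$ and $\omega=\min(s,T)^{\eta+1}$ we have
$$\|\nabla(\omega v)\|^2=\langle\omega\Delta_\tau v,\omega v\rangle+\|\omega'v\|^2 .$$
By \eqref{eq:poinc} the last term is absorbed, and letting $T\to\infty$ gives $\nabla v\in W^0$. Applying \eqref{eq:W} to cut-offs of $s^{\eta+1}\nabla v$ then gives $\nabla^2v\in W^0$.

The equation for $\Pi u$ splits into scalar equations $-v''+j(j+1)s^{-2}v=f$ with $j\ge0$, and $v'\in L^2$. If $j=0$ then $v'=\int_s^\infty f$. If $j>0$ then
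$$(2j+1)v=s^{-j}\Bigl(c+\int^s_{s_0}t^{j+1}f\,dt\Bigr)+s^{j+1}\int_s^\infty t^{-j}f\,dt .$$
In both cases Hardy's inequality gives $v\in W^2$, once $\eps$ is less than each positive $j$.
\end{proof}

\subsection{The moduli space}

A \emph{harmonic torsor of type $\tau$} is a solution of Hitchin's equations which lies in $D_\tau+W^1$ for some choice of unitary $\ka$-frames. It is \emph{irreducible} if $\ker d_D=\lz\cap\lk$. Let $\gM(\tau)$ be the space of isomorphism classes of irreducible ones.

Let $\cA_\la\subset\cA$ be the locus $(D^\la)^2=0$. The $G$-valued gauge transformations in $W^2$ act on it by conjugating $D^\la$.

\begin{prop}\label{prop:quot}
$\gM(\tau)$ is a second countable hyperk\"ahler orbifold of pure dimension. Near an irreducible solution, $\cA_\la$ is a complex manifold, with an $I_\la$-holomorphic submersion $r$ onto a chart of $\gM(\tau)$ which takes each point to a solution in its complex gauge orbit.
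\end{prop}

\begin{proof}
Suppose a unitary isomorphism $g$ takes $D_\tau+b$ to $D_\tau+b'$. In terms of the four components,
\begin{equation}\label{eq:gauge}
\nabla g=gb-b'g.
\end{equation}
Since $g$ is bounded, this identity and its derivative show that $g\in W^2$. So isomorphism is the same as $\mathcal K$-equivalence, and $\gM(\tau)$ is a disjoint union over countably many framed torsors. If $b_n,b_n'$ converge in $W^1$, then \eqref{eq:gauge} shows that the corresponding $g_n$ subconverge locally uniformly, and then in $W^2$ by dominated convergence. Thus $\mathcal K$ acts properly.

Let $D$ be an irreducible solution. By Lem.~\ref{lem:fred}, $\Delta_D$ maps onto the annihilator of $\lz$ in $W^0$. The components of $\mu$ take values in this annihilator, by integration by parts. From $\cD_Dd_D=(\Delta_D,0,0,0)$ we get the $L^2$-orthogonal decomposition
$$W^1=\ker\cD_D\ \oplus\ d_DW^2\ \oplus\ \bigoplus_{j=0}^2I_jd_DW^2 .$$
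So the implicit function theorem makes $\{D+b:\mu(D+b)=0,\ d_D^*b=0\}$ a manifold near $D$, with tangent space $\ker\cD_D$. By properness it is an orbifold chart. The three K\"ahler forms descend to closed forms, and so the metric is hyperk\"ahler (\cite{Hit} Lem.~6.8).

The dimension is $\operatorname{ind}\cD_\tau+4\dim\lz$. Two framed torsors are isomorphic outside a disc. On a closed surface, the index of $d+d^*$ twisted by a bundle depends only on the rank of the bundle. By excision, the dimension is therefore the same for all framed torsors.

The decomposition also shows that $\cA_\la$ is a complex submanifold near $D$. The linearisation of $\mu_\la(e^{iu}\cdot D')$ in $u$ at $(0,D)$ is $\pm\Delta_D$. Solving for $u$, and moving into the chart by a unitary gauge transformation, defines $r$. Its derivative is a complex gauge transformation followed by the projection to $\ker\cD$. This is $I_\la$-linear and onto.
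\end{proof}

\section{The Hitchin--Kobayashi correspondences}\label{sn:HK}

We use two results about vector bundles. A harmonic bundle is \emph{wild} if the characteristic polynomial of its Higgs field is meromorphic at $\alpha$.

\begin{thm}[\cite{Mo21} Thm.~1.1, for curves]\label{thm:Mo}
A good filtered $\la$-flat bundle on $(\Si,\alpha)$ has an adapted wild harmonic metric if and only if it is polystable of degree zero.
\end{thm}

Secondly, suppose $(D^\la)^2=0$, and $M$ is a positive Hermitian endomorphism such that $M^{1/2}\cdot D$ is a solution. Put $\partial^2=\partial_s^2+\partial_\vartheta^2$. Then \cite{S88} Lem.~3.1, applied on $(\IR^4,I_\la)$, gives
\begin{gather}
\partial^2\log\tr M^{\pm1}\ge-C|\mu(D)|,\label{eq:S1}\\
\partial^2\tr M^{\pm1}\ge C^{-1}|\nabla^DM|^2-C|\mu(D)|,\qquad
|\Delta_DM|\le C\bigl(|\nabla^DM|^2+|\mu(D)|\bigr).\label{eq:S2}
\end{gather}
The constants in \eqref{eq:S2} depend on a bound for $M^{\pm1}$.

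\begin{lem}\label{lem:parallel}
A section $v$ of a harmonic vector bundle with $D^\la v=0$ and subexponential growth is parallel, i.e.\ $\nabla^Dv=0$.
\end{lem}

\begin{proof}
If $v\ne0$ then $\log|v|$ is subharmonic and at most $o(s)$, so it is constant. Now use $\partial^2|v|^2=2|\nabla^Dv|^2$.
\end{proof}

\subsection{From Sobolev connections to good frames}

\begin{prop}\label{prop:frames}
Each $D\in\cA_\la$ defines a good $\la$-connection of type $\tau_\la$, to which the metric is adapted. Locally on $\cA_\la$, good frames may be chosen holomorphically in $D$.
\end{prop}

\begin{proof}
Conjugate by $\gamma^{-1}$ from Lem.~\ref{lem:model}. The $(0,1)$ part of $D^\la$ becomes $\db_Y+f$, where $\db_Y=\partial_{\bar w}+Y/4s$. Let $B_T$ be the strip $T\le s\le T+1$, and put $\|f\|_\circ=\sup_TT^{1+\eps}\|f\|_{L^4(B_T)}$. Define Banach spaces on the end:
\begin{align*}
\cX&=\{f:\ \|f\|_\circ<\infty,\ \ [\ph,f]\in L^2_{\eta+1}\},\\
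\cY&=\{u:\ \|u/s\|_\circ+\|du\|_\circ<\infty,\ \ [\ph,u],\,d[\ph,u]\in L^2_\eta,\ \ \db_Yu\in\cX\}.
\end{align*}
By Lem.~\ref{lem:sob} and \eqref{eq:poinc}, both coefficients of $\gamma^{-1}(D^\la-D_\tau^\la)\gamma$ lie in $\cX$. They become arbitrarily small there if set to zero for $s\le T$, with $T$ large. Any $u\in\cY$ is bounded and satisfies $\sum_{T\in\mathbb N}T^{2\eta}\|[\ph,u]\|^2_{L^4(B_T)}<\infty$. So the Leibniz rule makes $\cY$ a Banach algebra and $\cX$ a bimodule over it.

We claim that $\db_Y:\cY\to\cX$ has a bounded right inverse. Decompose into eigenspaces of $\ad Y$ and into Fourier modes. The operator becomes $\frac12(\partial_s+q+n/2s)$, with $n\in\mathbb Z$ and $q$ in a discrete set. For $q\ne0$ it has an inverse with kernel bounded by $Ce^{-\nu|s-s'|}$, which preserves all polynomial weights. For $q=0$ we integrate, losing one power of $s$; here we use $\eps\notin\frac12\mathbb Z$. Apply this to $f$ on $\mathfrak l$, with the weight of $\|\cdot\|_\circ$, and to $e^{kw}f\in L^2_{\eta+1}$ on $\lm_k$. On $\lm_k$ we get $e^{kw}u\in L^2_\eta$ and $\|u\|_{L^2(B_T)}=O(T^{-1-\eps})$. The bounds on the derivatives follow from the equation for the zero modes, and from elliptic estimates on the strips for the rest. This proves the claim.

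By the implicit function theorem we can now solve $-(\db_Ye^u)e^{-u}=f$ for $s\ge T$, with $u\in\cY$ taking values in $\g$ and holomorphic in $D$. After conjugating by $e^{-u}$, the $(0,1)$ part is that of the model. The $(1,0)$ part differs from the model by an element of $\cX$ plus $O(|du|+|u|/s+|[\ph,u]|)$, hence by an element of $L^2_{1/2}$.

Conjugating by $s^{Y/2}$ gives a holomorphic frame, in which the $\la$-connection is $\la d+((1+\la)\ph+N+\psi)dw$ with $s^{-Y/2}\psi s^{Y/2}\in L^2_{1/2}$. As $\psi$ is holomorphic, it has a limit $\psi_0$. Since $1/s\notin L^2_{1/2}$, all the $\ad Y$-weights of $\psi_0$ are at least $3$. By Lem.~\ref{lem:split} we may assume $\psi_0\in\lh$. Its component of lowest weight $n$ can be written $[\ph_0,x]+[N,x']$, with $x\in\lh$ a periodic constant of weight $n$, and $x'\in\g_a$ of weight $n-2$. A constant conjugation therefore removes this component, at the cost of terms of weight at least $\min(n+2,2n-2)>n$. After finitely many such steps $\psi_0=0$.
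\end{proof}

\subsection{Asymptotics of harmonic metrics}

\begin{prop}\label{prop:reg}
An adapted harmonic metric on a good $\la$-connection of type $\tau_\la$ defines a harmonic torsor of type $\tau$.
\end{prop}

\begin{proof}
Take a split frame and apply $m$ from Lem.~\ref{lem:model}. This gives $D=D_\tau+b$ with $|b|+|\nabla b|=O(e^{-\nu s})$. The harmonic metric is a positive $G$-valued function $M$, and we must show that $M^{1/2}\in W^2$. By \eqref{eq:S1} and the maximum principle, $M^{\pm1}$ is bounded.

Let $c$ run over a compact set of positive matrices commuting with $\ka,\ph,N,N^*$. Apply \eqref{eq:S2} after the constant gauge transformation $c^{1/2}$, which fixes the model. For $C'$ large, the bounded function
$$S_c=\tr(c^{-1}M+cM^{-1}-2)+C'e^{-\nu s}$$
then satisfies $\partial^2S_c\ge C^{-1}|\nabla M|^2$. Its first term is comparable to $|M-c|^2$. The average $\bar S_c(s)$ over $\vartheta$ is bounded and convex, hence non-increasing, and
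\begin{equation}\label{eq:convex}
\int_{s\ge t}(s-t)|\nabla M|^2\le C\bar S_c(t).
\end{equation}
In particular $\cE(T)=\int_{s\ge T}s|\nabla M|^2$ is finite.

Let $c_T$ be the mean over $T\le s\le2T$ of the projection of $M$ to the commutant of $\ka,\ph,N,N^*$. The projection is an average over a compact group, so $c_T$ stays in a compact set of positive matrices. By \eqref{eq:poinc}, the $1/s$ terms of $\nabla$, and the Poincar\'e inequality in $s$,
$$\int_{T\le s\le2T}|M-c_T|^2\le CT^2\int_{T\le s\le2T}|\nabla M|^2.$$
Averaging \eqref{eq:convex} over $t\in[T,2T]$ now gives the hole-filling inequality
$$\cE(4T)+\bar S_{c_T}(2T)\le C\bigl(\cE(T)-\cE(4T)\bigr)+O(e^{-\nu T}).$$
Hence $\cE(T)=O(T^{-2\delta})$ for some $\delta>0$. The mean value inequality then gives $|M-c_T|=O(T^{-\delta})$ for $s\ge2T+1$. So $M$ converges to some $c\in G$ commuting with the model, and after changing frame by $c^{1/2}$ we may assume $c=1$. Now $M$ is close to $1$ far out, so repeating the argument yields a $\delta$ depending only on $\tau$. We require $\eps<\delta$. Then $\nabla M\in L^2_\eta$.

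It remains to bound $\nabla^2u$, where $u=M-1=O(s^{-\delta})$. Let $\omega$ be a cut-off function of $s/T$, equal to $1$ on $[T,2T]$ and supported in $[T/2,4T]$, and take all norms over the latter region. Apply \eqref{eq:W} to $\nabla(\omega^2u)$ and use \eqref{eq:S2}:
$$\|\omega^2\nabla^2u\|_{L^2}\le C\|\omega\nabla u\|_{L^4}^2+O(T^{-3/2-\delta}).$$
Integrating $\int\omega^4|\nabla u|^4$ by parts gives
$$\|\omega\nabla u\|_{L^4}^2\le C\|u\|_{L^\infty}\bigl(\|\omega^2\nabla^2u\|_{L^2}+T^{-1}\|\nabla u\|_{L^2}\bigr).$$
Since $\|u\|_{L^\infty}\to0$, both left-hand sides are $O(T^{-3/2-\delta})$. Summing over dyadic $T$ gives $M\in W^2$, and then $M^{1/2}\in W^2$ by the chain rule.
\end{proof}

\subsection{Stability and irreducibility}

For a proper parabolic subalgebra $\lp\subset\g$, let $\beta_\lp$ be the element of the Levi subalgebra $\lp\cap\lp^*$ which is dual, under the trace form, to the character $X\mapsto\tr(\ad X|_\lp)$. It is non-zero, Hermitian, central in $\lp\cap\lp^*$, and orthogonal to the centre of $\g$.

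\begin{prop}\label{prop:stable}
A harmonic torsor of type $\tau$ is irreducible if and only if its $\la$-connection is stable. Every stable good $\la$-connection has an adapted harmonic metric.
\end{prop}

\begin{proof}
The bundles associated with a harmonic torsor are wild by Prop.~\ref{prop:frames}, and so are polystable of degree zero. Thus $\deg\lp\le0$ for every invariant $\lp$. If $\deg\lp=0$ then $\lp$ is a direct summand, so it is parallel by Lem.~\ref{lem:parallel}, and $i\beta_\lp\in\ker d_D$. Conversely if $u\in\ker d_D$ is not in $\lz$, the non-negative eigenspaces of $\ad(iu)$ give a proper parabolic $\lp$ which is a summand, and so has degree zero.

Now let $E$ be stable. By Thm.~\ref{thm:Mo}, tensor products of polystable bundles of degree zero are polystable. Any slope can be made zero by shifting the filtration at one puncture. Using Jordan--H\"older filtrations, it follows that tensor products of semistable bundles are semistable. So at each $x\in\Si^\circ$ the Harder--Narasimhan filtrations of the $E(W)$ form a tensor filtration, which is split by a real cocharacter $\zeta$ of $G$ (see \cite{Cor}). If $\zeta$ were not central, the non-negative part of $\ad E$ would be a proper parabolic of positive degree. So $\zeta$ is central, and being globally defined it lies in $\lz$. Then $\zeta=0$ by the condition on characters. Thus every $E(W)$ is semistable of degree zero.

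Such bundles form a Tannakian category, and $E$ gives a homomorphism from its group to $\hG$. Let $\Gamma$ be the image. A proper parabolic subalgebra preserved by $\Gamma$ would give an invariant $\lp$ of degree zero, so there is none. Now a closed subgroup of $\hG$ is linearly reductive if and only if each parabolic of $G$ that it normalises has a Levi subgroup that it normalises (\cite{BY} Props.~9 and 16). So $\Gamma$ is linearly reductive. Hence $E(V)$ is polystable, and it has an adapted harmonic metric $h$, with operators $A,\Phi,\Phi^*$.

The $\hG$-invariant tensors are parallel by Lem.~\ref{lem:parallel}. As $\hG$ is their stabiliser, $A$ is a connection on $E$, and $\Phi,\Phi^*$ take values in $\ad E$. The compact group $\Aut(E_x)\cap\mathrm U(h_x)$ fixes a point of $E_x/\hK$. Transporting this point by $A$ gives a metric on $E$. For this metric $A$ is unitary, and the $h$-skew-Hermitian elements of $\ad E$ remain skew-Hermitian. So it is harmonic. It differs from $h$ by an $A$-parallel endomorphism, so it is adapted.
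\end{proof}

\subsection{Comparison of the moduli spaces}

\begin{prop}\label{prop:compare}
$\MDol(\tau)$ and $\MDR(\tau)$ are algebraic orbifolds, analytically isomorphic to $(\gM(\tau),I_0)$ and $(\gM(\tau),I_1)$ respectively.
\end{prop}

\begin{proof}
By Props.~\ref{prop:frames}--\ref{prop:stable}, irreducible harmonic torsors give stable objects, and every stable object arises. An isomorphism $g$ between two such objects is parallel by Lem.~\ref{lem:parallel}. So $(g^*g)^{1/2}$ lies in $Z$, and $g(g^*g)^{-1/2}$ is a unitary isomorphism. Thus the points and the isotropy groups correspond.

Next we describe the algebraic structure. In the closure of the group generated by $\ka$, write $\ka=\ka'e^{2\pi i\zeta}$ with $\ka'$ of finite order and $\zeta$ small. Changing frames by $e^{-\zeta w}$ fixes the constant term of a $\ka$-periodic function and preserves the signs of its other exponents. So parahoric torsors are the same as torsors on an orbifold curve with isotropy $\ka'$. These form an algebraic stack, locally of finite type. Condition \eqref{eq:good} puts the polar part in one orbit of an algebraic group of jets, and so it is locally closed. Since orbit maps have local sections, any holomorphic family of good objects has good frames locally on the base. By Lem.~\ref{lem:split} it has split frames too.

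Given such a family near a stable member, trivialise the underlying smooth torsors, holomorphically in the parameter and compatibly with the split frames. Applying $m$ gives a holomorphic map to $\cA_\la$. By Prop.~\ref{prop:reg}, one fixed gauge transformation in $W^2$ takes the given member to a solution. Composing with $r$ gives a holomorphic map to a chart of $\gM(\tau)$, and shows that stability is an analytically open condition. Conversely, a local section of $r$ gives a holomorphic family of good objects, by Prop.~\ref{prop:frames}. These constructions are mutually inverse. The isomorphisms involved are continuous in the parameter and locally unique modulo $Z$, so they too are holomorphic.

Finally, for stable $E$ the $\la$-connection $E(V)$ is semistable, with fixed degree and pole orders. So the gaps between the Harder--Narasimhan slopes of its underlying bundle are bounded, and these bundles form a bounded family (as in \cite{Nit}). Their reductions to $\hG$ are bounded too, as $\GL(V)/\hG$ is affine. In a family of finite type the destabilising subbundles are bounded, so stability is constructible. Being analytically open, it is Zariski open.
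\end{proof}

\section{Integrability}\label{sn:int}

This section proves Thm.~\ref{thm:int}. The holomorphic symplectic form $\Omega$ of $\MDol(\tau)$ is induced by the form $\int\tr(\dot\Phi_1\wedge\dot A_2^{0,1}-\dot\Phi_2\wedge\dot A_1^{0,1})$ on $\cA_0$.

Consider an algebraic family of good Higgs torsors, stable or not, over a smooth base, equipped with jets of good frames of high order. Serre duality pairs $\Phi$ with the Kodaira--Spencer class of the framed torsor. This gives an algebraic one-form on the base,
$$\varpi=\int\tr(\Phi\wedge\dot A^{0,1}),$$
where $\dot A^{0,1}$ is taken to vanish near the punctures. For a stable family, $d\varpi$ is the pullback of $\Omega$. In any case $d\varpi$ is independent of the frames. Indeed two choices differ by a map to the stabiliser of the polar part, and $\varpi$ changes by the pullback of the invariant one-form defined by the polar part. On the stabiliser that one-form is closed.

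Let $\cM$ be a component of $\MDol(\tau)$, of dimension $2d$. Choose a variety $U$, \'etale over $\cM$, carrying such a family with frames. Choose a smooth variety $\overline U$, containing $U$ as a dense open subset, such that $\chi$ extends to a projective morphism $\overline U\to\IA$. The key statement is the following.

\begin{prop}\label{prop:extend}
$\Omega$ extends holomorphically to $\overline U$.
\end{prop}

\begin{proof}
Pass to the vector bundles $E(V)$, and change the frames by $e^{-\delta Yw}$ with $\delta>0$ small. This makes $N$ decay, so we get a family of good $\GL(V)$-Higgs bundles of type $(\ka e^{-2\pi i\delta Y},\ph,0)$. The form $\varpi$ is unchanged. View these bundles on an orbifold curve $\widetilde\Si$.

Let $R$ be the local ring of a prime divisor of $\overline U$. We extend the family over the regular two-dimensional orbifold $\widetilde\Si\times\operatorname{Spec}R$. Since $\chi$ is regular on $\overline U$, the characteristic polynomial of $\Phi$ is integral at the generic point of the special fibre. So $\Phi$ preserves a lattice there. This extends the Higgs bundle away from finitely many closed points. The reflexive hull is locally free, and $\Phi$ extends to it with the same bound on its poles.

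The isotropy representations are constant in the family. By Lem.~\ref{lem:closed}, the polar parts on the special fibre are still in the orbit of $\ph$. So jets of good frames exist over an \'etale extension of $R$. They give a regular one-form $\varpi'$ with $d\varpi'=\Omega$. Thus $\Omega$ has no pole along any divisor.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:int}]
Any linear function on $\IA$ has the form $\sum_j\int\beta_j\tr\Phi^j$, for smooth tensors $\beta_j$ compactly supported in $\Si^\circ$. Up to sign, its Hamiltonian flow fixes $\Phi$ and is given by
$$\db\ \longmapsto\ \db+t\sum_jj\,\beta_j\operatorname{pr}_\g(\Phi^{j-1}).$$
So these functions Poisson commute. If $\Phi$ lies in a parabolic $\lp$ then so does $\operatorname{pr}_\g(\Phi^{j-1})$, since it is orthogonal to the nilradical under the trace form. So the flows change neither the invariant parabolics nor their degrees. Hence they preserve stability, and are complete on $\cM$.

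Let $y$ be a general point of $\chi(\cM)$. The fibre $\cM_y$ is smooth, and it is coisotropic by Poisson commutativity. The fibre $\overline U_y$ is smooth and projective. The subset $U_y$ is dense in it, and has dense image in $\cM_y$.

The restriction of $\Omega$ to $\overline U_y$ is holomorphic, and it is exact on $U_y$. Its cohomology class is thus of type $(2,0)$, and is also a combination of classes of divisors. So the class vanishes, and hence so does the form. Therefore $\cM_y$ is Lagrangian and $\dim\chi(\cM)=d$.

Choose linear functions $f_1,\dots,f_d$ which are coordinates on $\chi(\cM)$ at $y$. Their flows commute, are complete, and have open orbits in $\cM_y$. So each component of $\cM_y$ is $\IC^d/\Lambda$ for a discrete subgroup $\Lambda$. The form $\Omega^d/df_1\wedge\dots\wedge df_d$ is a translation invariant volume form on it. By Prop.~\ref{prop:extend} its pullback extends holomorphically to the compact manifold $\overline U_y$, so it is square integrable. Thus $\IC^d/\Lambda$ has finite Haar measure, and is compact. Being algebraic, it is an abelian variety.
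\end{proof}

\section{Completeness}\label{sn:complete}

\subsection{Properness of the Hitchin map}

Assume that $N=0$ at each puncture, and that every harmonic torsor of type $\tau$ is irreducible.

\begin{prop}\label{prop:proper}
Any sequence $(E_n,\Phi_n)$ in $\gM(\tau)$ on which $\chi$ is bounded has a convergent subsequence.
\end{prop}

\begin{proof}
For a harmonic bundle on a disc, a bound on the eigenvalues of $\Phi$ gives a bound on $|\Phi|$ on any smaller disc (\cite{S92} Lem.~2.7). So the curvatures are locally bounded. By Uhlenbeck compactness \cite{Uhl} and elliptic regularity, a subsequence converges smoothly on compact subsets of $\Si^\circ$, up to unitary isomorphism, to a solution $(E,\Phi)$. We must control the ends.

On a fixed end $s\ge s_0$, view $E_n$ as an equivariant holomorphic torsor on a closed disc, a cyclic cover of the original one. The loop group decomposition $LG=LK\cdot L^+G$ (\cite{PS} Thm.~8.1.1) gives a holomorphic trivialisation which is unitary on the boundary circle. It is unique up to a constant in $K$. So in this trivialisation the deck transformation acts by a constant in $\hK$. This constant is $G$-conjugate, and hence $K$-conjugate, to the isotropy element $\ka'$. We obtain $\ka$-frames on $s\ge s_0$, in the parahoric class, in which the metrics $M_n^{\pm1}$ are uniformly bounded on the circle $s=s_0$.

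Write $\Phi_n=\theta_ndw$ in these frames, and let $k$ be the top exponent of $\ph$. By the maximum principle $e^{-kw}\theta_n$ is uniformly bounded, so a subsequence converges. By Lem.~\ref{lem:closed} the limiting polar part is in the orbit of $\ph$. A local section of the orbit map and Lem.~\ref{lem:split} give a convergent sequence of parahoric gauge transformations making the frames split. They can be taken to be constants times exponentials of finite sums, and so are defined on all of $s\ge s_0$. Using the maximum principle again,
$$\theta_n=\ph+\psi_n,\qquad |\psi_n|+|[\ph,\psi_n]|\le Ce^{-\nu s},$$
with $C$ independent of $n$. Hence $|[\theta_n,\theta_n^*]|\le Ce^{-\nu s}$, and \eqref{eq:S1} bounds $M_n^{\pm1}$ uniformly on the whole end.

The frames therefore subconverge to a split frame of $(E,\Phi)$, in which the limit metric and its inverse are bounded. By Prop.~\ref{prop:reg} the limit has type $\tau$, and so it is irreducible. Identify $E_n$ with $E$ using the frames far out on the ends, and the unitary isomorphisms on a compact set, interpolating on an annulus. The Higgs operators then converge in $W^1$. Applying the fixed gauge transformation of Prop.~\ref{prop:reg}, followed by $r$, gives convergence in $\gM(\tau)$.
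\end{proof}

\begin{proof}[Proof of completeness in Thm.~\ref{thm:complete}]
Let $B\subset\Si^\circ$ be a closed disc. The gauge invariant function $\|\Phi\|_{L^2(B)}$ is Lipschitz for the $L^2$ metric, so it is bounded on bounded subsets of $\gM(\tau)$. It controls $\int_B|\tr\Phi^j|^{2/j}$ for each $j$. As $\IA$ is a finite dimensional space of meromorphic differentials, it therefore controls $\chi$. By Prop.~\ref{prop:proper}, closed bounded subsets are compact.
\end{proof}

\subsection{Generic types}\label{ss:generic}

Let $\Xi\subset\g$ be the set of all the elements $\beta_\lp$. It is a finite union of $K$-orbits. Call $\tau$ \emph{generic} if
$$\sum_{a\in\alpha}\tr(\beta_a\ph_{0,a})\ne0\qquad\text{for every choice of }\beta_a\in\Xi\cap\g_a .$$
Since $\ph_{0,a}$ is central in $\g_a$, it is enough to take $\beta_a$ in a fixed $*$-stable Cartan subalgebra of $\g_a$. So there are finitely many conditions, and there are none if some $\g_a$ equals $\lz$. The next lemma completes the proof of Thm.~\ref{thm:complete}.

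\begin{lem}
If $\tau$ is generic then every harmonic torsor of type $\tau$ is irreducible.
\end{lem}

\begin{proof}
Otherwise the proof of Prop.~\ref{prop:stable} gives a parallel section $u=\beta_\lp$. As in \eqref{eq:gauge} it lies in $W^2$, so it has limits $u_a\in\Xi\cap\g_a$. Let $\pi_c$ be the polynomials giving the spectral projectors of $u$ on $V$. On an end, $g=\sum_c\pi_c(u_a)\pi_c(u)$ lies in $W^2$, tends to $1$, and conjugates $u$ to $u_a$. Since $[\ph,g]\in L^2$, the holomorphic form $\tr(u\Phi)$ differs from $\tr(u_a\ph)dw$ by a square integrable form. So its residue at $a$ is $-\tr(u_a\ph_{0,a})$. The residue theorem now contradicts genericity.
\end{proof}

\section{Application to wild character varieties}\label{sn:betti}

\subsection{The Betti space}

At each puncture let $Q$ be as in Lem.~\ref{lem:model}, and take the irregular class given by the exponential terms of $-2Q$. Let $\cR$ be the corresponding wild representation variety. By \cite{twcv} it is a smooth twisted quasi-Hamiltonian $\prod_aH_a$-space of pure dimension, with moment map given by the formal monodromies $h_a$.

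The Riemann--Hilbert--Birkhoff correspondence identifies the groupoid $[\cR/\prod H_a]$ with that of the meromorphic connections having these irregular classes. It is an equivalence of tensor categories for vector bundles \cite{MR,LR}, and so it applies to $\hG$ (compare \cite{gbs} Appendix A, \cite{HS2} \S2). For a holomorphic family with constant irregular class and a holomorphically varying formal solution, the Stokes data vary holomorphically (\cite{Sib}, \cite{Mo11} Chs.~3--4).

The Betti weight is $\xi=\ph_0+\ph_0^*$. Let $\mathsf P=\mathsf{LU}\subset H$ be the parabolic subgroup on whose Lie algebra $\ad\xi\ge0$. Put
\begin{equation}\label{eq:sigma}
\sigma=\ka^{-1}e^{2\pi i(\ph_0^*-\ph_0)},\qquad \cC=\text{the $\mathsf L$-conjugacy class of }\sigma e^{-2\pi iN},
\end{equation}
and let $\cR_\tau\subset\cR$ be the locus where $h_a\in\cC_a\mathsf U_a$ for all $a$. The following is the twisted irregular version of the correspondence in \cite{logahoric}.

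\begin{lem}\label{lem:RH}
The groupoid of good connections of type $\tau_1$ is equivalent to $[\cR_\tau/\prod\mathsf P_a]$.
\end{lem}

\begin{proof}
A class of frames is determined by a finite jet, so we may work formally. By Lem.~\ref{lem:split} we can take $\psi$ in $\lh$. A term $\psi_qe^{-qw}$ can then be removed by a gauge transformation tending to $1$, apart from its component on which $\ad(2\ph_0)=q$. This leads to the normal form
$$d+\bigl(2\ph+N+e^{-2\ph_0w}Re^{2\ph_0w}\bigr)dw,\qquad R\in\Lie\mathsf U,\quad \sigma R\sigma^{-1}=R.$$
It has the solution $e^{-2Q}e^{-(N+R)w}$, with formal monodromy $h=\sigma e^{-2\pi i(N+R)}$. By the Jordan decomposition, every element of $\cC\mathsf U$ is $\mathsf P$-conjugate to such an $h$.

The formal isomorphisms between two normal forms are the maps $e^{-2\ph_0w}pe^{2\ph_0w}$, where $p\in H$ conjugates one formal monodromy to the other. Such a map is in the parahoric group exactly when $p\in\mathsf P$. So a parahoric structure of type $\tau_1$ on a meromorphic connection is the same as a $\mathsf P$-orbit of formal solutions with monodromy in $\cC\mathsf U$.
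\end{proof}

Invariant subbundles of $\ad E$ correspond to Stokes sublocal systems. By the residue theorem applied to the determinant, the degree of one is the sum over $\alpha$ of the weights that the $\xi$-filtrations induce on it (as in \cite{S90,HS1}). This sum is upper semicontinuous on the Grassmannian. So the stable locus $\cR_\tau^{\rm st}$ is Zariski open. Define $\MB(\tau)=[\cR_\tau^{\rm st}/\prod\mathsf P_a]$, with $Z$ removed as usual.

\begin{proof}[End of the proof of Thm.~\ref{thm:main}]
The annihilator of the image of the derivative of the moment map is the Lie algebra of the stabiliser (\cite{AMM} Prop.~4.1, whose proof is unchanged by the twist). The annihilator of the tangent space of $\cC\mathsf U$ lies in $\Lie\mathsf P$. At a stable point these two annihilators therefore meet only in $\lz$. Both $\prod\cC_a\mathsf U_a$ and the image of the moment map lie locally in a leaf of the foliation orthogonal to $\lz$, and within this leaf they are transverse. So $\MB(\tau)$ is an algebraic orbifold of pure dimension.

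The normal form in Lem.~\ref{lem:RH} can be chosen holomorphically in families. So $\MDR(\tau)\to\MB(\tau)$ is holomorphic, and it is bijective on points and on isotropy groups. It is thus injective on small charts. The source is second countable and of pure dimension, so the two dimensions agree. An injective holomorphic map between manifolds of the same dimension is a local isomorphism, and the result follows.
\end{proof}

\subsection{Betti weight zero}

\begin{proof}[Proof of Cor.~\ref{cor:wcv}]
Write a formal monodromy in the given class as a commuting product of elliptic, hyperbolic and unipotent parts. The last two lie in $H$, since $H$ has finite index in the normaliser of the exponential torus. The elliptic part, the compact exponential torus, the imaginary powers of the hyperbolic part, and an $\mathrm{SU}(2)$ for the unipotent part in their centraliser, lie in one compact group. Conjugate it into $\hK$. Then \eqref{eq:sigma} can be solved for a type $\tau$ with $\ph_0$ skew-Hermitian.

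For this type $\xi=0$ and $\mathsf P=H$, and every invariant subbundle has degree zero. So stability is irreducibility in the sense of \cite{BY}, and $\MB(\tau)=\MB^{\rm irr}(\cC)$. Parts 1) and 2) now follow from Theorems \ref{thm:main}--\ref{thm:complete}.

For 3), choose $*$-stable Cartan subalgebras $\mathfrak t_a\subset\g_a$ containing $Y$. Change the good frames of the connection by $e^{\zeta_aw}$, where $\zeta_a\in\mathfrak t_a$ is Hermitian, orthogonal to $\lz$, and close to $-\delta Y$, with $\delta>0$ small. The nilpotent part now decays, and $2\ph_0$ is replaced by $2\ph_0-\zeta_a$. The connection is still stable, since it has no invariant parabolics and the degrees attached to characters are unchanged. The new centralisers still have $\mathfrak t_a$ as Cartan subalgebras. Each $\beta_a\in\Xi\cap\mathfrak t_a$ is non-zero and orthogonal to $\lz$, so the new type is generic when $(\zeta_a)$ avoids finitely many hyperplanes. Thm.~\ref{thm:complete} then applies.
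\end{proof}

\begin{eg}
Let $\hG=\GL_n(\IC)\rtimes\mathbb Z/2$, where the generator $\iota$ acts by $g\mapsto g^{-T}$, and let $\cF$ be the connected double cover of $\Si^\circ=\IC^*$. Take a tame pole at $0$. At $\infty$ take $\ka=\iota$ and $\ph=\ph_{1/2}e^{w/2}$, with $\ph_{1/2}$ diagonal with distinct eigenvalues. This is the twisted wild character variety of Dubrovin--Ugaglia mentioned in \cite{BY}. Its points are the unipotent upper triangular matrices $S$, modulo conjugation by diagonal sign matrices. Fixing the class at $0$ fixes $S$ up to congruence $S\mapsto gSg^T$.

Here $\g_\infty=0$, so every type is generic and every Stokes local system is irreducible. Hence, for any such matrix $S_0$, the variety
$$\{S\text{ unipotent upper triangular}:\ S\text{ is congruent to }S_0\}$$
is a hyperk\"ahler manifold, and it is complete if $S_0S_0^{-T}$ is diagonalisable. For $n=3$ the complete ones include the cubic surfaces $x^2+y^2+z^2-xyz=c$ with $c\ne0,4$.
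\end{eg}

\begin{thebibliography}{99}
\small
\bibitem{AMM} A.~Alekseev, A.~Malkin and E.~Meinrenken, \emph{Lie group valued moment maps}, J. Differential Geom. 48 (1998).
\bibitem{BKV} D.~Baraglia, M.~Kamgarpour and R.~Varma, \emph{Complete integrability of the parahoric Hitchin system}, arXiv:1608.05454.
\bibitem{Biq} O.~Biquard, \emph{Fibr\'es de Higgs et connexions int\'egrables: le cas logarithmique (diviseur lisse)}, Ann. Sci. \'Ecole Norm. Sup. 30 (1997).
\bibitem{BB} O.~Biquard and P.~Boalch, \emph{Wild non-abelian Hodge theory on curves}, Compos. Math. 140 (2004).
\bibitem{BGM} O.~Biquard, O.~Garc\'ia-Prada and I.~Mundet i Riera, \emph{Parabolic Higgs bundles and representations of the fundamental group of a punctured surface into a real group}, Adv. Math. 372 (2020).
\bibitem{logahoric} P.~Boalch, \emph{Riemann--Hilbert for tame complex parahoric connections}, Transform. Groups 16 (2011).
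\bibitem{gbs} P.~Boalch, \emph{Geometry and braiding of Stokes data; fission and wild character varieties}, Ann. of Math. 179 (2014).
\bibitem{hit70} P.~Boalch, \emph{Wild character varieties, meromorphic Hitchin systems and Dynkin diagrams}, arXiv:1703.10376.
\bibitem{twcv} P.~Boalch and D.~Yamakawa, \emph{Twisted wild character varieties}, arXiv:1512.08091.
\bibitem{BY} P.~Boalch and D.~Yamakawa, \emph{Polystability of Stokes representations and differential Galois groups}, arXiv preprint (2023), version of December 2025.
\bibitem{Bot} F.~Bottacin, \emph{Symplectic geometry on moduli spaces of stable pairs}, Ann. Sci. \'Ecole Norm. Sup. 28 (1995).
\bibitem{Cor} C.~Cornut, \emph{Filtrations and buildings}, Mem. Amer. Math. Soc. 266 (2020).
\bibitem{ES} M.~Eper and Sz.~Szab\'o, \emph{Rank three representations of Painlev\'e systems: III. Dolbeault structure, spectral correspondence}, arXiv:2509.00418.
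\bibitem{FN} L.~Fredrickson and A.~Neitzke, \emph{Moduli of wild Higgs bundles on $\mathbb{CP}^1$ with $\IC^\times$-actions}, Math. Proc. Cambridge Philos. Soc. 171 (2021).
\bibitem{Hit} N.~Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. 55 (1987).
\bibitem{Hit2} N.~Hitchin, \emph{Stable bundles and integrable systems}, Duke Math. J. 54 (1987).
\bibitem{HKSZ} P.~Huang, G.~Kydonakis, H.~Sun and L.~Zhao, \emph{Tame parahoric nonabelian Hodge correspondence on curves}, arXiv:2205.15475.
\bibitem{HS1} P.~Huang and H.~Sun, \emph{Meromorphic parahoric Higgs torsors and filtered Stokes $G$-local systems on curves}, arXiv:2212.04939.
\bibitem{HS2} P.~Huang and H.~Sun, \emph{Filtered Stokes $G$-local systems in nonabelian Hodge theory on curves}, arXiv:2404.13553.
\bibitem{LL} J.~C.~Lee and S.~Lee, \emph{Symplectic leaves of meromorphic Hitchin systems}, arXiv:2606.31123.
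\bibitem{LR} M.~Loday-Richaud, \emph{Stokes phenomenon, multisummability and differential Galois groups}, Ann. Inst. Fourier 44 (1994).
\bibitem{Mar} E.~Markman, \emph{Spectral curves and integrable systems}, Compos. Math. 93 (1994).
\bibitem{MR} J.~Martinet and J.-P.~Ramis, \emph{Elementary acceleration and multisummability I}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 54 (1991).
\bibitem{Mo11} T.~Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque 340 (2011).
\bibitem{Mo21} T.~Mochizuki, \emph{Good wild harmonic bundles and good filtered Higgs bundles}, SIGMA 17 (2021), 068.
\bibitem{Nit} N.~Nitsure, \emph{Moduli space of semistable pairs on a curve}, Proc. London Math. Soc. 62 (1991).
\bibitem{PS} A.~Pressley and G.~Segal, \emph{Loop groups}, Oxford University Press, 1986.
\bibitem{Sab} C.~Sabbah, \emph{Harmonic metrics and connections with irregular singularities}, Ann. Inst. Fourier 49 (1999).
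\bibitem{Sib} Y.~Sibuya, \emph{Perturbation of linear ordinary differential equations at irregular singular points}, Funkcial. Ekvac. 11 (1968).
\bibitem{S88} C.~Simpson, \emph{Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. 1 (1988).
\bibitem{S90} C.~Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. 3 (1990).
\bibitem{S92} C.~Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).
\bibitem{Uhl} K.~Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. 83 (1982).
\bibitem{WWW} B.~Wang, X.~Wen and Y.~Wen, \emph{On the generic fibers and true base of parabolic $\mathrm{SO}_{2n}$-Hitchin systems}, arXiv:2508.15714.
\end{thebibliography}

\end{document}
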